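# A Decision Procedure for Arbitrary Word Equations with Acyclic Length Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Word equations with length constraints were recently shown to be undecidable. The known decidable fragments keep the arithmetic general and restrict the equations, for instance to straight-line or chain-free form. This paper places no restriction on the equations. We allow arbitrary word equations, regular constraints and Presburger formulas, and ask only that the lengths and letter counts joining strings to integers do not form a cycle. We prove that satisfiability is then decidable, and that every unsatisfiable instance is already refuted by finitely many thresholds and congruences. The procedure rests on a Parikh-type theorem: the lengths taken by a variable in the solutions of any word equation form an ultimately periodic set, up to a nowhere dense set of exceptions.

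## 1 Introduction

Symbolic execution of a program that handles text produces constraints over two sorts. Strings are concatenated, compared and matched against regular expressions, while their lengths flow into integer computations. Each sort is decidable on its own: word equations with regular constraints by Makanin and Schulz [17, 21], and linear arithmetic by Presburger.

The combination is not. For letter counts this is due to Büchi and Senger [4]. For lengths the question stayed open for more than fifty years. Undecidability proofs have now been given by Gambhir [10] and by Mansutti and Starchak [18], who also credit an announcement by Li. The task that remains is to find out which combinations can be decided.

The existing answers restrict the equations. The straight-line programs of Lin and Barceló [15] and of Chen et al. [6], and the chain-free constraints of Abdulla et al. [1], forbid cyclic dependencies among string variables. Lin and Majumdar [16] treat regular-oriented equations, and Day and Konefal [8] treat quadratic equations in two unknowns. For unrestricted equations, one can handle conditions on a single length at a time, because these are regular. This leads to the following problem: *find a decidable class that has genuine equalities between lengths and allows every word equation.*

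Consider its simplest instance. Two unrelated systems of equations are given, and we ask for solutions in which a variable of the first is as long as a variable of the second. The set of lengths of a variable need not be semilinear; it can be the set of composite numbers. Solution sets are EDT0L languages [7], but that class also has the squares and the powers of two as length sets. Even a pumping lemma would not suffice. The sets $\{4^j(2k+1)\}$ and $\{2\cdot 4^j(2k+1)\}$ are disjoint unions of arithmetic progressions, yet no threshold and modulus separate them.

*Contribution.* We group a constraint into string blocks and arithmetic blocks, and draw an edge for each length or letter count passed between them. If this graph is a forest, then satisfiability is decidable (Theorem 1). The blocks themselves are arbitrary, and a straight-line program in the sense of [6] may serve as an arithmetic block.

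The key result (Theorem 2) concerns a single block. There is one modulus $C$ such that every long solution can be pumped into any finer congruence class within its own class modulo $C$. To prove this we pump a solution simultaneously at all of its scales. We then show, by a rank argument over the $p$-adic integers, that the losses incurred at successive scales cannot accumulate.

The closest earlier work is [8], where length abstractions of *quadratic* equations are shown to differ finitely from unions of arithmetic progressions. Diekert, Natterer and Thumm [9, Problem 1.1] ask whether infinitely many solutions force arbitrarily high powers, and report positive answers for quadratic and two-variable equations. One application of our Proposition 2 yields such powers. The decision procedure needs the stronger, uniform statement.

Several ideas in the proof are borrowed. Positions unrelated to any cut can be changed freely, as in [13, 20]. Exponents of long powers obey a linear system, as in [14, 17]. Our forest of equivalence classes follows the extension graphs of [2, 5]. The pumping operation imitates a Dehn twist, and our case distinction mirrors the Rips theory of systems of isometries [3, 11]. None of these is used as a black box.

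We do not locate the exact border of decidability. A single equality $|x|=|y|$ *inside one system* is already a cycle, and that case is not settled here.

Section 2 fixes notation, and Section 3 defines the constraints. Section 4 develops the decision procedure, Section 5 gives consequences and limits, and Section 6 concludes. The appendices contain the proofs of Propositions 2 and 3.

## 2 Preliminaries

*Numbers.* A *progression* is a set $\{a+jd\mid j\in\mathbb N\}$ with $a\in\mathbb N$ and difference $d\ge1$. A set $A\subseteq\mathbb N$ *fills* a residue class if every progression in that class contains a progression that lies in $A$. Vectors are compared coordinatewise. Presburger arithmetic is decidable, and its definable sets are the finite unions of linear sets [12].

*Strings.* Let $\Sigma$ be a finite alphabet. A *measure* is a morphism $\|\cdot\|$ from $\Sigma^*$ to $(\mathbb N,+)$; length and letter counts are examples. A *word equation* is a pair $U=V$ of strings of letters and variables. A solution $\sigma$ assigns possibly empty strings to the variables so that $\sigma(U)=\sigma(V)$. Satisfiability of Boolean combinations of word equations and regular constraints is decidable [17, 21].

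*Finite monoids.* For a finite monoid $M$ put $\omega=|M|!$, so that $u^\omega$ is idempotent for all $u\in M$. Finite monoids are *stable*: if $MuM=MuvM$, then $u\in uvM$ [19].

## 3 Acyclic Constraints over Strings and Integers

**Definition 1 (Acyclic constraints).** A *string block* is a Boolean combination of word equations and regular constraints. An *arithmetic block* is a Presburger formula. A *constraint* is a conjunction of blocks with pairwise disjoint sets of variables and of *connections* $i=\|x\|$. Here $i$ is an integer variable, $x$ is a string variable, and each connection has its own measure.

The *block graph* has the blocks as vertices and one edge for each connection. The constraint is *acyclic* if this multigraph is a forest.

A quantity such as $|x|+2|y|$ needs only one connection, since the string block can contain $z=xyy$.

*Example 1.* In the block $y\in a^+b\ \wedge\ yz=zy\ \wedge\ x=yyz$, the length of $x$ ranges over the composite numbers. Take several copies of this block and connect the length of $x$ in each copy to one Presburger formula. The result is acyclic, and it asks whether the formula has a solution in composite numbers.

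For $q\ge1$ write $u\equiv_q v$ if $u=v$, or if $u,v\ge q$ and $u\equiv v\pmod q$. The *$q$-relaxation* of a constraint replaces each connection $i=\|x\|$ by $i\equiv_q\|x\|$.

**Theorem 1.** *An acyclic constraint is satisfiable if and only if all its $q$-relaxations are satisfiable. Satisfiability of acyclic constraints is decidable.*

*Remark 1.* The procedure of [6] reduces a straight-line program, with transducers, replaceAll, reverse, substring and indexOf, to cost-enriched automata and linear arithmetic. By Parikh's theorem, the integer inputs for which the program is feasible form an effectively semilinear set. Such a program, on its own string variables, can therefore be used as an arithmetic block.

## 4 Decision Procedure for Acyclic Constraints

We first isolate a property shared by both kinds of block (Section 4.1). We then establish it for string blocks (Section 4.2) and derive the procedure (Section 4.3).

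### 4.1 Pumpable Relations

The *relation* of a block with $k$ connections is the set $\Lambda\subseteq\mathbb N^k$ of values that its solutions give to them.

**Definition 2 (Pumpable relations).** A relation $\Lambda\subseteq\mathbb N^k$ is *pumpable* if for every coordinate $i$ and every $Q\ge1$ there is $C\ge1$ with the following property. For each $v\in\Lambda$ with $v_i\ge C$, the set
$$\{w_i\mid w\in\Lambda,\ w\ge v,\ w\equiv v\ (\mathrm{mod}\ Q)\}$$
fills the class of $v_i$ modulo $C$.

Every multiple of a suitable $C$ is suitable. Hence finite unions of pumpable relations are pumpable.

**Proposition 1.** *The relation of an arithmetic block is pumpable.*

*Proof.* It suffices to treat a linear set. If $v_i$ exceeds the $i$-th coordinate of the base point, then some period $p$ has $p_i>0$. Use the points $v+jQp$, with $C$ a large multiple of $Qp_i$. ∎

**Theorem 2.** *The relation of a string block is pumpable.*

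### 4.2 Twists of a Solution

Fix an equation $U=V$ with $n=|UV|$, a morphism $\mu:\Sigma^*\to M$ to a finite monoid, a solution $\sigma$, and a measure that is positive on all letters. A *constant* is a positive number that depends only on $n$ and $|M|$.

*Links.* Put $W=\sigma(U)=\sigma(V)$. The *points* $0,\dots,|W|$ are the gaps between letters, and $W[y,z]$ is the factor between the points $y$ and $z$. A *cut* is a point where a symbol of $U$ or $V$ begins or ends. There are at most $n$ cuts.

A *band* consists of two occurrences $[s,s+\ell]$ and $[s',s'+\ell]$ of the same variable. Its *links* are the pairs $(s+j,s'+j)$ with $0\le j\le\ell$. Such a link has *left margin* $j$ and *right margin* $\ell-j$, and its *margin* is the smaller of the two.

Let $\approx_{a,b}$ be the equivalence generated by the links with left margin at least $a$ and right margin at least $b$. Write $\approx_t$ for $\approx_{t,t}$. A point $y$ is *$d$-periodic* if $y\approx_{2d}y+d$, and an interval is $d$-periodic if all its points are. Shifting a chain of links gives three facts.

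- **(F1)** If $y\approx_{a,b}y'$, then $y+j\approx_{a+j,\,b-j}y'+j$ for $-a\le j\le b$. If also $y\ne y'$, then $W[y-a,y+b]=W[y'-a,y'+b]$.
- **(F2)** If $y\approx_t y+d$, then $y+j$ is $d$-periodic for $|j|\le t-2d$.
- **(F3)** If $y\approx_t y'$ and $|j|+3d\le t$, then $y+j$ is $d$-periodic exactly when $y'+j$ is.

*Labellings.* A *labelling* $\lambda$ assigns a string $\lambda(y)$ to each point $y<|W|$. Put $\lambda[y,z]=\lambda(y)\cdots\lambda(z-1)$. We regard $W$ as the labelling $y\mapsto W[y,y+1]$. A labelling *respects* the link $(s+j,s'+j)$ if $\lambda[s,s+j]=\lambda[s',s'+j]$.

A link is *$r$-protected* if its margin is at least $r$ and the following happens for no $d\le r/20$: in one of the two occurrences, all points between the link and the point at distance $5d$ from one end are $d$-periodic.

**Definition 3 (Coherent labellings).** For $r\ge1$, a labelling $\lambda$ is *$r$-coherent* if

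- **(C1)** $\lambda(y)=W[y,y+1]$ at every cut $y<|W|$;
- **(C2)** $\lambda$ respects the last link of every band and all $r$-protected links;
- **(C3)** for each $y$ there is $h\in[y-r,y]$, with no cut in $(h,y]$, such that $\mu(W[h,y]\lambda(y))=\mu(W[h,y+1])$.

By convention, $W$ is the only $0$-coherent labelling.

If $r'\le r$, then $r$-protected links are $r'$-protected, so $r'$-coherent labellings are $r$-coherent. Induction on $z$ in (C3) gives the next fact.

- **(F4)** If $\lambda$ is $r$-coherent, $h\le y\le z$, and $h$ is a cut or $h\le y-r$, then $\mu(W[h,y]\lambda[y,z])=\mu(W[h,z])$.

Thus a coherent labelling defines a solution with the same $\mu$-values as $\sigma$. Let $\operatorname{len}\lambda$ be the column vector of the measures of its variables, followed by an entry $1$.

Suppose that $\lambda$ respects $(s+j,s'+j)$. Then $\|\lambda[0,s'+j]\|-\|\lambda[0,s+j]\|$ equals $\|\lambda[0,s']\|-\|\lambda[0,s]\|$, which is a fixed integer linear form in $\operatorname{len}\lambda$. Summing along a chain gives the last fact.

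- **(F5)** For every chain of links from $z$ to $z+d$ there is an integer row vector $\varphi$ such that $\|\lambda[z,z+d]\|=\varphi\operatorname{len}\lambda$ for all coherent $\lambda$ that respect the chain.

*Twists.* A *twist* consists of an interval $[z,z+d]$ with $d\ge1$, a *pattern* $\pi$ from points to $\mathbb N$, a *depth* $r'\in\mathbb N$, and an integer row vector $\varphi$. For $N\in\mathbb N$ it sends $\lambda$ to the labelling
$$\lambda^N(y)=c^{\,\omega N\pi(y)}\lambda(y),\qquad\text{where } c=\lambda[z,z+d].$$

**Proposition 2.** *There is a constant $C_0$ such that every interval $I$ of length $r\ge C_0$ has a twist, with $[z,z+d]\subseteq I$, satisfying the following.*

1. *The pattern is positive at some interior point of $I$, and its sum over any interval of length $r$ is at most $C_0$.*
2. *If $\lambda$ is $r'$-coherent, then every $\lambda^N$ is $r$-coherent and $\|\lambda[z,z+d]\|=\varphi\operatorname{len}\lambda$.*
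3. *Either $r'=0$ and $d\le C_0$, or $1\le r'\le\min(d,r/2)$ and $d\le C_0r'$.*

The proof is in Appendices B and C. Condition 2 lets us nest twists. The next proposition, proved in Appendix A, controls the effect of arbitrarily many nested twists.

**Proposition 3.** *For all $B,D\ge1$ there is $C\ge1$ with the following property. Let $k\ge1$. Let $\varphi_0,\dots,\varphi_k$ be integer row vectors and $\kappa_1,\dots,\kappa_{k+1}$ integer column vectors of dimension $D$, with $1\le\varphi_{t-1}\kappa_t\le B$ for $1\le t\le k+1$. Put*
$$f(N_1,\dots,N_k)=\varphi_0\,(\mathrm{Id}+N_1\kappa_1\varphi_1)\cdots(\mathrm{Id}+N_k\kappa_k\varphi_k)\,\kappa_{k+1}.$$
*Then, modulo any $q\ge1$, the polynomial $f$ takes on $\mathbb N^k$ every value in $f(0)+C\mathbb Z$.*

The point is that $C$ does not depend on $k$.

*Proof of Theorem 2.* A disequality is equivalent to a disjunction of equations with new variables. A conjunction of equations can be joined into one by a fresh separator, which regular constraints exclude from the variables. Taking finite unions, we may therefore assume that the block is one equation $U=V$ containing all variables, together with prescribed values under a morphism $\mu$.

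Fix $Q$ and a coordinate $\|x\|$. Enlarge $M$ so that $\mu$ records all the measures of the block modulo $Q$. Let $\sigma$ be a solution with $\|\sigma(x)\|$ large. Our new solutions will arise from $\sigma$ by insertions and will keep its $\mu$-values. So they automatically satisfy $w\ge v$ and $w\equiv v\pmod Q$.

We first make the measure positive. Call a letter *heavy* if its measure is positive. Split $W$ immediately before each heavy letter, discard the prefix that precedes the first one, and regard the pieces as new letters. If $\sigma(y)$ contains a heavy letter, write $\sigma(y)=\alpha\,\sigma'(y)\,\beta$, where $\alpha$ precedes the first heavy letter and $\beta$ starts at the last one. Replace $y$ by $\alpha y\beta$ in the equation, and replace all other variables by their values.

This gives an equation over the new letters with at most $2n$ symbols and the solution $\sigma'$. Its solutions translate back to solutions of $U=V$, and the measures of the new letters are positive and bounded. Since the constant in Proposition 2 does not depend on the alphabet, we may assume that the measure is positive.

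Let $I_1$ be an occurrence of $x$, of length $r_1\ge C_0$. Apply Proposition 2 to $I_t$, obtaining $[z_t,z_t+d_t]$, a pattern $\pi_t$, a form $\varphi_t$ and a depth $r_{t+1}$. If $r_{t+1}\ge C_0$, continue with $I_{t+1}=[z_t,z_t+r_{t+1}]$. By condition 3 the process stops at some $t=k$, and $d_k\le C_0^2$.

By condition 2 we can apply twist $k$ to $W$, then twist $k-1$ to the result, and so on, with arbitrary exponents $N_k,\dots,N_1$. The final labelling is coherent and defines a solution.

Let $\kappa_t$ list, for each variable, $\omega$ times the sum of $\pi_t$ over one of its occurrences, with last entry $0$. This does not depend on the occurrence, because twisting $W$ gives a solution. Twist $t$ multiplies $\operatorname{len}\lambda$ by $\mathrm{Id}+N_t\kappa_t\varphi_t$. Let $\varphi_0$ select the coordinate of $x$, and put $\kappa_{k+1}=\operatorname{len}W$. The measure of $x$ in the new solution is then the polynomial $f$ of Proposition 3.

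We check the hypothesis of that proposition. For $1\le t<k$, apply condition 2 for twist $t$ both to $W$ and to the result of applying twist $t+1$ to $W$ with exponent $1$. Subtracting gives
$$\varphi_t\kappa_{t+1}=\omega\sum_{z_t\le y<z_t+d_t}\pi_{t+1}(y).$$
By conditions 1 and 3 this lies between $1$ and $\omega C_0(C_0+1)$. The same bounds hold for $\varphi_0\kappa_1$. Finally, $\varphi_k\kappa_{k+1}=\|W[z_k,z_k+d_k]\|$ is positive and bounded. So Proposition 3 gives a modulus $C$ independent of $\sigma$.

Let $R$ be a progression of difference $q$ in the class of $\|\sigma(x)\|=f(0)$ modulo $C$. Choose exponents for which $f$ is congruent to the elements of $R$ modulo $q$. The slope of $f$ in $N_1$ is $\varphi_0\kappa_1$ times the measure of a nonempty string, so it is positive. Increasing $N_1$ by multiples of $q$ gives a progression of values, and a tail of it lies in $R$. ∎

### 4.3 The Decision Procedure

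Given an acyclic constraint, carry out the following steps for $q=1,2,\dots$

**Step I: Checking the relaxation.** Try every assignment of $\equiv_q$-classes to the connections. A class is a regular constraint for a string block and a Presburger constraint for an arithmetic block, so each block can be decided separately. If no assignment satisfies all blocks, report *unsatisfiable*.

**Step II: Searching for a solution.** Try all strings of length at most $q$ for the string variables, and decide the remaining arithmetic. If this succeeds, report *satisfiable*.

Both answers are sound for every constraint. Acyclicity is needed only for termination.

*Proof of Theorem 1.* A solution satisfies every relaxation, and Step II eventually finds one if one exists. It remains to show that the constraint is satisfiable if all its relaxations are.

Take a solution of the $j!$-relaxation for every $j$. Each edge receives two values, one from each of its blocks. Pass to a subsequence along which, for each edge, either both values are one fixed number, or both tend to infinity. By a diagonal argument, we may also assume that their residues modulo each integer are eventually constant.

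Delete each edge of the first kind and add its value to both blocks as a constraint. The blocks remain string blocks and arithmetic blocks. For a remaining edge $e$, let $R_e(C)$ be the eventual residue class modulo $C$. It is the same for the two ends of $e$.

*Claim.* For each edge $e$ and each of its two sides, the set $A$ of values of $e$ for which that subtree is satisfiable fills $R_e(C)$ for some $C$.

We use induction on the subtree. Let $\Lambda$ be the relation of its root block. Coordinate $0$ belongs to $e$. Coordinates $1,\dots,k$ belong to the edges $e_1,\dots,e_k$ leading to the children, which have sets $A_l$ and moduli $C_l$. We have a sequence in $\Lambda$ whose coordinates all tend to infinity, and pumping its terms preserves this.

Put $Q_0=C_1\cdots C_k$, and let $C$ be given by Definition 2 for coordinate $0$ and $Q_0$. Let $R_0\subseteq R_e(C)$ be any progression, with difference $d_0$. Pump the late terms of the sequence so that coordinate $0$ lies in $R_0$.

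For $l=1,\dots,k$ proceed as follows. Put $Q_l=Q_{l-1}d_{l-1}$, and let $C'$ be a multiple of $C_l$ that is suitable for coordinate $l$ and $Q_l$. Pass to a subsequence on which coordinate $l$ lies in one class modulo $C'$. This class is contained in $R_{e_l}(C_l)$, so it contains a progression $R_l\subseteq A_l$, say with difference $d_l$. Pump coordinate $l$ into $R_l$. The earlier coordinates stay in their progressions, because they do not decrease and they keep their residues modulo $Q_l$.

Finally, pump coordinate $0$ of one late term with modulus $Q_kd_k$. This gives a progression of values inside $R_0$, each realised with coordinate $l$ in $A_l$ for all $l\ge1$. This progression lies in $A$, which proves the claim.

A block without edges is satisfiable. In any other tree of the forest, choose an edge. The sets for its two sides fill a common class, so they intersect, and the tree is satisfiable. ∎

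## 5 Consequences and Limits

Call a language *expressible* if it is the set of values of one variable in the solutions of a string block. This is the notion of [13], with regular constraints added.

**Corollary 1.** *The set $A$ of lengths of an expressible language is contained in an ultimately periodic set $\hat A$ such that $\hat A\setminus A$ is nowhere dense: every progression contains a progression that avoids it.*

*Proof.* Take $C$ from Theorem 2 with $Q=1$. Add to $A$ all numbers that are at least $C$ and congruent modulo $C$ to some element of $A$ that is at least $C$. ∎

Example 1 shows that $\hat A\setminus A$ can be infinite.

**Corollary 2.** *Existential Presburger arithmetic remains decidable when extended by positive occurrences of predicates "$i$ is the length of a string in $L$", for expressible languages $L$. In particular, it is decidable whether two expressible languages contain strings of equal length.*

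*Proof.* After conversion to disjunctive normal form, the block graph of each disjunct is a star. ∎

The first statement of Theorem 1 fails for the shortest possible cycle.

*Example 2.* Take the blocks $y\in a^*b\wedge xy=yx$ and $i\ge2\wedge j=i+1$, with the connections $i=|y|$ and $j=|x|$. This is unsatisfiable, because $|y|$ divides $|x|$. Its $q$-relaxation is satisfied by $|y|=i=q+1$, $j=q+2$ and $|x|=2q+2$.

With arbitrary cycles, satisfiability is undecidable [10, 18].

## 6 Conclusion

Arbitrary word equations can be combined with arbitrary linear arithmetic, provided that the two meet along a forest. The procedure needs only a solver for word equations with regular constraints and a solver for Presburger arithmetic. We have not implemented it, and we claim no complexity bound. Two natural cases remain open: one linear constraint with coefficients of both signs inside a single system, and systems that each expose two lengths.

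## A Proof of Proposition 3

The polynomial $f$ is multilinear. For $s_1<\dots<s_j$, the coefficient of $N_{s_1}\cdots N_{s_j}$ is
$$(\varphi_0\kappa_{s_1})(\varphi_{s_1}\kappa_{s_2})\cdots(\varphi_{s_j}\kappa_{k+1}).$$
Let $g$ be the greatest common divisor of these coefficients for $j\ge1$.

*Bounding $g$.* No prime $p>B$ divides the coefficient of $N_1\cdots N_k$. Fix a prime $p\le B$, and let $b$ be least with $p^b>B$. We work over the ring $\mathbb Z_p$ of $p$-adic integers, with valuation $v_p$.

Let $A_t$ be the module generated by the rows
$$(\varphi_0\kappa_{s_1})\cdots(\varphi_{s_{j-1}}\kappa_{s_j})\,\varphi_{s_j}\qquad(j\ge1,\ s_1<\dots<s_j\le t).$$
If $\alpha\in A_{t-1}$, then both $\alpha$ and $(\alpha\kappa_t)\varphi_t$ lie in $A_t$. Moreover $A_k\kappa_{k+1}=g\mathbb Z_p$.

We show that for $1\le t\le k$ there is a direct summand $S$ of $\mathbb Z_p^D$, of some rank $\rho$, such that
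$$p^{2b\rho}S\subseteq A_t\qquad\text{and}\qquad\varphi_t\in S+p^b\mathbb Z_p^D .$$

For $t=1$ we have $p^b\varphi_1\in A_1$. Since $v_p(\varphi_1\kappa_2)<b$, the row $\varphi_1$ is $p^e$ times a primitive row with $e<b$. Let $S$ be spanned by that primitive row.

For $t>1$, choose $\alpha\in S$ congruent to $\varphi_{t-1}$ modulo $p^b$. Then $\alpha\kappa_t\equiv\varphi_{t-1}\kappa_t\pmod{p^b}$, so $v_p(\alpha\kappa_t)<b$. Hence $p^{2b\rho+b}\varphi_t\in A_t$.

If $\varphi_t\in S+p^b\mathbb Z_p^D$, keep $S$. Otherwise the image of $\varphi_t$ in the free module $\mathbb Z_p^D/S$ is $p^e$ times a primitive element, with $e<b$. Adjoining that element gives a direct summand $S'$ of rank $\rho+1$ with $p^eS'\subseteq S+\mathbb Z_p\varphi_t$. Therefore $p^{2b(\rho+1)}S'\subseteq A_t$, which completes the induction.

For $t=k$ we obtain $\alpha\in S$ with $v_p(\alpha\kappa_{k+1})<b$ and $p^{2bD}\alpha\in A_k$. So $v_p(g)<(2D+1)b$. Thus $g$ divides a number $C$ that depends only on $B$ and $D$.

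*Attaining all residues.* Fix a prime $p$. Among the nonconstant monomials whose coefficient has valuation $v_p(g)$, choose one whose set $X$ of variables is minimal under inclusion. Keep one variable of $X$, set the others in $X$ to $1$, and set all variables outside $X$ to $0$.

The result is affine in the remaining variable. Its slope has valuation $v_p(g)$, and its constant term is congruent to $f(0)$ modulo $g$. So it takes every value of $f(0)+g\mathbb Z$ modulo any power of $p$. The Chinese remainder theorem combines the primes dividing $q$. ∎

## B Proof of Proposition 2: The Periodic Case

**Lemma 1.** *There is a constant $E\ge20$ with the following property. Suppose that $I$ has length $r$ and contains a $d$-periodic interval $Z$ of length $|Z|\ge\max(Ed,\varepsilon r)$, where $\varepsilon>0$. Then $I$ has a twist satisfying conditions 1–3, with a bound $C_0$ that depends only on $n$, $|M|$ and $\varepsilon$.*

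*Proof.* We may take $d$ minimal such that $Z$ is $d$-periodic. Choose $z$ with $[z-3d,z+4d]\subseteq Z$. The twist has interval $[z,z+d]$ and depth $r'=d$, so condition 3 holds.

*Consequences of minimality.* If $d'\le d/2$, then no $d$ consecutive points of $Z$ are $d'$-periodic. Otherwise (F3), applied to $y\approx_{2d}y+d$, would make all of $Z$ $d'$-periodic.

Put
$$Y=\{y\mid y+j\approx_{2d}z+j\text{ for }0\le j\le d\}.$$
Points of $Y$ are at least $d$ apart. Indeed, if two were at distance $j$ with $0<j<d$, then $z\approx_{2d}z+j\approx_{2d}z+d$. By (F2) with $d'=\min(j,d-j)$, this would contradict the previous paragraph.

Next consider a link of margin at least $2d-1$ whose points are $\approx_{2d-1}$-equivalent to a point of $[z,z+d]$. It is $d$-protected. Otherwise, for some $d'\le d/20$, there would be $d$ consecutive $d'$-periodic points starting or ending at the link, and (F3) would transfer them to $Z$.

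So a $d$-coherent $\lambda$ respects all these links. For $y\in Y$ and $0\le j<d$, it respects a chain from $y+j$ to $z+j$ and also the shift of that chain by $1$. Hence $\lambda[y,y+d]=c$ for all $y\in Y$, where $c=\lambda[z,z+d]$. The form $\varphi$ comes from (F5).

*A linear system.* A *run* is a maximal sequence $y,y+d,y+2d,\dots$ in $Y$. All points between its first and last point are $d$-periodic. *Mark* the pair $(k,i)$ if the $i$-th point of some run with $k$ points lies within $4d$ of a cut. At most $9n$ pairs are marked.

For each $k$, the unmarked indices form maximal intervals, which we call *segments*. Each segment will receive a multiplicity. The pattern $\pi$ places this multiplicity at one chosen index of the segment, in the same way in all runs with $k$ points.

Fix a band. The points of $Y$ at distance at least $3d$ from both ends correspond to each other in the two occurrences. They split into maximal *stretches* of difference $d$. A stretch is *exceptional* if one of its points is within $4d$ of an end of the occurrence. Any other stretch is a whole run in both occurrences, so the two copies receive the same pattern.

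An exceptional stretch consists of whole segments and at most $9n$ marked points. We require its two copies to have the same total multiplicity. Over all bands this gives a homogeneous system $Ax=0$ with coefficients in $\{-1,0,1\}$. It involves only the segments of those $k$ that have a mark, so it has at most $18n$ unknowns. The vector $s$ of segment sizes satisfies each equation up to an error of $9n$.

For large $E$, the interval $Z$ contains at least $s_0=|Z|/(20nd)$ consecutive points of a run that belong to one segment $\xi$. If $\xi$ is not among the unknowns, give it multiplicity $1$ and give all other segments multiplicity $0$.

Otherwise let $S$ be the set of unknowns of size at least $s_\xi/E_1$, where $E_1$ is a constant fixed below. By Farkas' lemma, one of the following exists:

- a nonnegative integer solution supported on $S$ with $x_\xi\ge1$;
- an integer row $\upsilon$ such that $\upsilon A$ is nonnegative on $S$ and at least $1$ at $\xi$.

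Up to repeated rows there are only boundedly many triples $(A,S,\xi)$. So there is a constant $C_1$, independent of $E_1$, that bounds the entries of $x$, or both the entries of $\upsilon A$ and the $1$-norm of $\upsilon$.

Put $E_1=36nC_1$. In the second alternative, $s_\xi/2\le\upsilon As\le9nC_1$. This is impossible once $E$ is so large that $s_0>(\omega+1)E_1$. So the first alternative holds.

In each segment with positive multiplicity, choose an index preceded by at least $\omega$ indices of that segment. For $\xi$, choose it so that the corresponding point is interior to $Z$. Every copy of such a segment spans at least $s_0d/E_1\ge\varepsilon r/(20nE_1)$, and these spans are disjoint. This gives condition 1.

*Coherence.* Let $\lambda$ be $d$-coherent. Property (C1) is preserved, because $\pi$ vanishes at cuts.

A stretch with $k$ points and total multiplicity $w$ contributes $c^{k+\omega Nw}$. Also, $\lambda$ respects the links at the points of the stretch and at distance $d$ after them. Hence $\lambda^N$ respects every link that $\lambda$ respects, except possibly links between the first and last point of an exceptional stretch. Such a link is not the last link of its band, and it is not $r$-protected, because $d\le r/20$. This proves (C2).

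Finally, put $u=W[z,z+d]$. Since $W[z-d,z]=u$, fact (F4) gives $\mu(uc)=\mu(uu)$. Therefore $\mu(u^\omega c^\omega)=\mu(u^{2\omega})=\mu(u^\omega)$. Every point in the support of $\pi$ is preceded by a copy of $u^\omega$ that contains no cut. Taking $E\ge\omega$, we obtain (C3). ∎

## C Proof of Proposition 2: The Remaining Cases

By Lemma 1 we may assume the following, for a constant $\varepsilon$ of our choice.

**(N)** $I$ contains no $d$-periodic interval of length at least $\max(Ed,\varepsilon r)$.

The constants below are chosen in the order $D,K_0,\eta,T,\beta_0,K_2,\beta_2,\eta',K_1,\beta_1,\theta,\varepsilon$, and $r$ is large in terms of all of them. We arrange that $\beta_1\le\beta_0,\beta_2$.

### Step I: Choosing an interval and a range of scales

For a subinterval of $I$, consider the two-sided ideal generated by its $\mu$-value. If a subinterval of relative length at least $\theta$ generates a strictly larger ideal, pass to it. After at most $|M|$ rounds we reach an interval $I'$, of length $r_1\ge\theta^{|M|}r$, in which all subintervals of length at least $\theta r_1$ generate the same ideal. Let $I^+$ be the middle third of $I'$.

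The links defining $\approx_{a,b}$ are translates of those defining $\approx_{0,a+b}$. So the number of classes of $\approx_{a,b}$ depends only on $a+b$; call it $\mathrm{cl}(a+b)$. Increasing $t$ by one removes at most one link from each band, so $0\le\mathrm{cl}(t+1)-\mathrm{cl}(t)\le n^2$.

Suppose that $t$ is not the length of a variable. Form the bipartite graph whose nodes are the classes of $\approx_{0,t+1}$ and of $\approx_{1,t}$, and whose edges are the classes of $\approx_{1,t+1}$. Each edge joins the two nodes that contain it. The components are the classes of $\approx_{0,t}$. The cycle rank is nonnegative, so
$$\mathrm{cl}(t+2)-2\,\mathrm{cl}(t+1)+\mathrm{cl}(t)\ge0 .$$
Call $t$ *critical* if it is the length of a variable or this second difference is nonzero. The number of critical values is therefore bounded by a constant.

For an integer $m_*$ put $a=\lceil\beta_1m_*/10\rceil$ and $m_j=a+2^{T-j}m_*$ for $0\le j\le T$. By trying boundedly many disjoint ranges, choose $m_*$ so that

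- $[2a,2m_0]$ contains no critical value;
- $m_0\le r_1/(100(T+1))$;
- $m_*/r_1$ is bounded below by a constant independent of $\theta$ and $\varepsilon$.

We can then take $\theta$ and $\varepsilon$ so small that $\lfloor\beta_1m_*\rfloor\ge\max(\theta r_1,2\varepsilon r)$. Together, (F2) and (N) now give:

**(N1)** If $y\in I^+$, $\beta_1m_*\le t\le m_0$, and $y\approx_t y+d$ with $d\ge1$, then $d>t/(2E)$.

### Step II: Classes that avoid the cuts

Suppose that for some $m=m_j$, a class $e$ of $\approx_m$ contains a point $y_0\in I^+$ and has no point within $m$ of a cut. Choose $0\le i<i'\le|M|$ with $\mu(W[y_0,y_0+i])=\mu(W[y_0,y_0+i'])$. Take the twist of depth $0$ with interval $[y_0+i,y_0+i']$, whose pattern is the indicator of $e+i$.

Every link has both or neither of its points in $e+i$, so the twisted labelling respects all links. The factor $W[y,y+i]$ is the same for all $y\in e$ and absorbs the inserted string, which gives (C3). Points of $e$ are at least $m$ apart: a shorter shift of $e$ is connected by links of margin at least one, and if it met $e$ it would be contained in $e$, which is impossible for a finite set. This gives condition 1. For $\varphi$ take the constant form. So the proposition holds in this case.

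From now on, for every $j$, each class of $\approx_{m_j}$ that meets $I^+$ has a point within $m_j$ of a cut.

### Step III: A forest with long paths

Let $I_0$ be the middle third of $I^+$, and obtain $I_{j+1}$ by extending $I_j$ by $m_j$ on both sides. These intervals remain well inside $I^+$. Let $P_j$ count the classes of $\approx_{m_j}$ that meet $I_j$. By (N1) and Step II,
$$m_j/(2E)\le P_j\le3nm_j .$$
Choose $T$ with $(1+\eta)^T>12nE$. Then some $j<T$ satisfies $2P_{j+1}\le(1+\eta)P_j$. Fix it, and put $m=m_j$.

Define a graph $\mathcal F$ as follows. Its *edges* are the classes of $\approx_m$. Its *left nodes* are the classes of $\approx_{a,m}$, and its *right nodes* are the classes of $\approx_{m,a}$. Each edge joins the left node and the right node that contain it.

Every band is shorter than $2a$ or longer than $2m$. So the components of $\mathcal F$ are the classes of $\approx_a$, and its cycle rank is
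$$\mathrm{cl}(2m)-2\,\mathrm{cl}(a+m)+\mathrm{cl}(2a)=0 .$$
Thus $\mathcal F$ is a forest. An edge that shares a node with another edge contains a point within $m$ of a cut. There are at most $3nm$ such edges.

Let $\mathcal F_0$ consist of the $P_j$ edges that meet $I_j$, with their end nodes. Shifting by $\pm(m-a)/2$ and using (F1) shows that $\mathcal F_0$ has at most $P_{j+1}$ left nodes and at most $P_{j+1}$ right nodes. So it has at most $2P_{j+1}-P_j\le\eta P_j$ components.

**Claim 1.** *Let $\beta_1\le\beta\le1$. Suppose that a node contains a point $y$ with $y\approx_{\beta m}y_0\in I^+$. Then its points are more than $\beta m/(2E)$ apart, and its degree is at most $D/\beta$, where $D=5nE$.*

*Proof.* Suppose that a left node contains $y$, $y'$ and $y'+d$, where $1\le d\le\beta m/(2E)$. For $2d\le i\le m-3d$, fact (F1) gives
$$y+i\approx_{2d}y'+i\approx_{2d}y'+d+i\approx_{2d}y+d+i .$$
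By (F3), the interval $[y_0+2d,\,y_0+\beta m-3d]$ is $d$-periodic. This contradicts (N). For a right node, the same argument applies to the interval $[y_0-\beta m+3d,\,y_0-3d]$. The degree bound follows by counting the points of the node within $m$ of a cut. ∎

The *barriers* are the points $s$ and $s\pm m$, for cuts $s$. There are at most $3n$ of them. The *$K$-ball* of an edge consists of the nodes within distance $K$ of its end nodes. An edge meeting $I^+$ is *$(K,\beta)$-good* if all points in the nodes of its $K$-ball are at distance at least $\beta m$ from the barriers. In that case these points are joined to one another by links of margin at least $\beta m$ within the ball, and Claim 1 applies to all nodes of the ball.

**Claim 2.** *For all $K$ and $\zeta>0$ there is $\beta>0$, depending only on $K,\zeta,n,E$, such that all but $\zeta m$ of the edges meeting $I^+$ are $(K,\beta)$-good.*

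*Proof.* We use induction on $K$, starting with the empty condition for $K=-1$ and $\beta=1$. Suppose that an edge is $(K-1,\beta)$-good but not $(K,\beta')$-good, where $\beta'\le\beta$. It is joined by a path of at most $K+1$ nodes to a node with a point within $\beta'm$ of a barrier.

Claim 1 applies with $\beta$ to every node on this path, since the last node shares an edge with the previous one or contains the given edge. There are at most $6n(2\beta'm+1)$ possible last nodes. So there are at most $6n(2\beta'm+1)(D/\beta)^{K+1}$ such edges. Choose $\beta'$ small enough. ∎

Two edges $e$ and $e+d$, with $d\ge1$, are *parallel* if no interval $[y,y+d]$ with $y\in e$ contains a barrier. In that case the intermediate translates $e+i$ are distinct edges, and the intervals $[y,y+d]$ are pairwise disjoint. If one of the two edges meets $I^+$, then $d<m$ by Step II.

The edges without barrier points split into maximal families of consecutive parallel edges. The last edge of a family has a point immediately before a barrier, so there are at most $3n$ families.

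Put $K_0=3n+1$ and $\eta=1/(2D^{2K_0+1})$. Degrees in $\mathcal F_0$ are at most $D$. So the components of $\mathcal F_0$ that have no path of $2K_0+1$ edges contain at most $P_j/2$ edges in total. In any other component, each edge is within bounded distance of the middle edge of such a path. The number of middle edges is therefore at least a constant times $m$. By Claim 2, one of them, say $e_*$, is $(K_0,\beta_0)$-good for a suitable constant $\beta_0$.

Put $h=\lfloor\beta_0m/2\rfloor$ and $J=\{e_*+i\mid0\le i<h\}$. The edges of $J$ are parallel and meet $I^+$. Shifting the path through $e_*$ by $i<h$ gives a path through $e_*+i$, because no barrier is crossed and the margins exceed $a$.

A *side* of an edge is the component containing one of its end nodes after the edge is deleted. By the choice of $K_0$, we obtain the following.

**(P)** Each side of each $e\in J$ contains a path, starting at $e$, on which two edges are parallel and meet $I^+$.

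### Step IV: Finding a track

For a function $\tau$ from nodes to $\{0,1,2\}$ and an edge $e$, let $\delta\tau(e)$ be the value at the left node of $e$ minus the value at its right node. Call $\tau$ a *track* if there are parallel edges $e_+$ and $e_-$ such that

- $\delta\tau(e_\pm)=\pm1$, and $\delta\tau=0$ on all other edges;
- $\tau$ vanishes at both end nodes of every parallel edge strictly between $e_+$ and $e_-$.

**Claim 3.** *There are a track and a $(K_1,\beta_1)$-good edge whose $K_1$-ball contains the support of the track and a path from a node of $e_+$ to a node of $e_-$. One of $e_+,e_-$ meets $I^+$.*

*Proof.* Choose $K_2$ with $6nm/K_2\le h/4$. Choose $\beta_2$ so that at most $h/4$ edges of $J$ fail to be $(K_2,\beta_2)$-good. Choose $\eta'$ with $11\eta'm\le h/4$ and $22\eta'<\beta_2/(8E)$. Finally, choose $K_1\ge3n/\eta'$, and choose $\beta_1$ so that at most $\eta'm$ edges of $J$ fail to be $(K_1,\beta_1)$-good. These choices are independent of $m$, because $h/m\ge\beta_0/3$.

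*Case 1: some $(K_1,\beta_1)$-good edge $e\in J$ has a side with fewer than $K_1$ edges.* For an edge $f$ in this side, let $B(f)$ be the side of $f$ away from $e$. By (P), some $f$ meeting $I^+$ is parallel to an edge in $B(f)$. Among such edges choose $f'$ with the smallest shift from $f$ in absolute value.

Take $\tau=1_{B(f)}\pm1_{B(f')}$, with the sign that makes $\delta\tau(f)$ and $\delta\tau(f')$ opposite. It is nonnegative, because $B(f')\subseteq B(f)$. By the choice of $f'$, no parallel edge strictly between $f$ and $f'$ touches $B(f)$. So $\tau$ is a track as required.

*Case 2: there is no such edge.* Delete the edges of $J$. Call the resulting components that are incident with $J$ *regions*, and let the *degree* of a region be the number of incident edges of $J$. At most $3nm/K$ regions have $K$ or more edges.

A region of degree $1$ is a side of an edge of $J$. It has at least $K_1$ edges, or that edge is not good. So there are at most $2\eta'm$ regions of degree $1$. The regions and $J$ form a forest, whose average degree is below $2$. Hence the degrees that are at least $3$ sum to at most $6\eta'm$.

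Call $e\in J$ *tame* if it is $(K_1,\beta_1)$-good and both its regions have degree $2$ and fewer than $K_1$ edges. By these estimates, at most $11\eta'm$ edges of $J$ are not tame.

Let $e$ be tame. Let $R_1$ contain its left node and $R_2$ its right node, and let $e_1,e_2$ be the other edges of $J$ at these regions. They are distinct, since $\mathcal F$ is a forest.

- If $R_1$ contains the right node of $e_1$, then $1_{R_1}$ is a track.
- If $R_2$ contains the left node of $e_2$, then $1_{R_2}$ is a track.
- Otherwise $1_{R_1\cup R_2}$ is a track, unless $e$ lies between $e_1$ and $e_2$ in the order of $J$.

Suppose, for a contradiction, that every tame edge $e$ lies between its two partners. Let $e+\Delta(e)$ be the higher partner. A tame edge is the higher partner of at most one tame edge, and any edge is the higher partner of at most two. So the tame edges split into at most $22\eta'm$ increasing sequences, each of which ends with a step to an edge that is not tame. Hence
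$$\sum_{e\text{ tame}}\Delta(e)\le22\eta'mh .$$

On the other hand, at least $h/4$ tame edges are $(K_2,\beta_2)$-good and have two regions with fewer than $K_2$ edges. For such an edge $e$ and $y\in e\cap I^+$, we have $y\approx_{\beta_2m}y+\Delta(e)$. By (N1), $\Delta(e)>\beta_2m/(2E)$. The sum therefore exceeds $\beta_2mh/(8E)$, contrary to the choice of $\eta'$. ∎

### Step V: From the track to the twist

Write the two edges $e_\pm$ as $e$ and $e+d$ with $1\le d<m$. Choose $z\in e$ so that $z$ or $z+d$ lies in $I^+$. Let $\pi(y)$ and $\pi'(y)$ be the values of $\tau$ at the left node and the right node containing $y$. Put
$$k=\lfloor\beta_1m\rfloor\qquad\text{and}\qquad r'=\min(d,\lfloor k/E\rfloor).$$
The twist has interval $[z,z+d]$, pattern $\pi$ and depth $r'$. Condition 3 holds because $d<m$.

The pattern is positive on $e_+$. It is supported on boundedly many nodes, whose points are more than $\beta_1m/(2E)$ apart by Claim 1. This gives condition 1.

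Call the points in the nodes of the ball *anchors*. Every link at an anchor is $r'$-protected. Indeed, its margin is at least $\beta_1m$, and both its points are $\approx_{\beta_1m}$-equivalent to a point of $I^+$. If the link were unprotected because of some $d'\le r'/20$, then (F3) would give a $d'$-periodic interval in $I$ of length at least $\beta_1m/2\ge Ed'$. This contradicts (N).

Let $\lambda$ be $r'$-coherent, and put $c=\lambda[z,z+d]$. The points $z$ and $z+d$ are joined by links at anchors, so (F5) gives $\varphi$. Each $y\in e$ is joined to $z$ by links within $e$, and the shifts of these links by $d$ are links within $e+d$. Hence $\lambda[y,y+d]=c$ for all $y\in e$.

It remains to show that $\lambda^N$ is $r$-coherent. Property (C1) holds because no anchor is a cut.

*Property (C2).* A band shorter than $2a$ contains no anchor and is unaffected. Consider a band longer than $2m$. At a link with right margin at least $m$, the two points have the same value of $\pi$: either they lie in the same left node, or the left margin is below $a$ and neither is an anchor. Since $\lambda$ respects the links at all insertion points, $\lambda^N$ respects every $r$-protected link. Symmetrically, $\pi'$ agrees on the links with left margin at least $m$.

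For the last link, let $t$ be the end of one of the two occurrences. Replace $\pi$ by $\pi'$ on $(t-m,t]$. Both $t-m$ and $t$ are barriers, so each interval $[y,y+d]$ with $y\in e$ lies wholly inside or wholly outside this range.

The two patterns differ only by moving one unit between $y$ and $y+d$. Both vanish strictly between these points, and $\lambda[y,y+d]=c$. The replacement therefore only commutes a power of $c$ past $c$, and it does not change the label of the occurrence. After making it in both occurrences, the two patterns agree at every link. So $\lambda^N$ respects the last link.

*Property (C3).* By (F1), all anchors are preceded by the same string $u$ of length $k$, with no cut inside it. In particular, $W[z-k,z+d]=vu$ for some string $v$. Since $r'\le k$, fact (F4) gives $\mu(uc)=\mu(vu)$.

By the choice of $I'$, the elements $\mu(u)$ and $\mu(vu)=\mu(u)\mu(c)$ generate the same ideal. Stability gives $\gamma\in M$ with $\mu(u)=\mu(v)\mu(u)\gamma$. Iterating, we get $\mu(u)=\mu(v)^\omega\mu(u)\gamma^\omega$, and so $\mu(v)^\omega\mu(u)=\mu(u)$. Consequently
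$$\mu(uc^\omega)=\mu(v^\omega u)=\mu(u).$$
Every insertion is thus absorbed by the $k\le r$ letters that precede it. This proves (C3) and completes the proof of Proposition 2. ∎
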